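\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\dem}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\Box$\medskip}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hnc}{\mathbb H^n_{\mathbb C}}
\newcommand{\hdc}{\mathbb H^2_{\mathbb C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\bs}{\backslash}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\F}{\mathcal F}
\newcommand{\Ray}{\mathcal R}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Heis}{\operatorname{Heis}}
\newcommand{\card}{\operatorname{Card}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dvol}{\,d\mathrm{vol}}

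\title{Linked chains and thin groups in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every lattice of $\PU(2,1)$, in particular every Picard
modular group, contains a convex cocompact free subgroup with critical
exponent greater than $3.19$. This disproves Yue's gap conjecture,
which predicted the upper bound $3$. We deduce counting formulas with
such an exponent for thin orbits of rational points and of arithmetic
chains in the Heisenberg group. We also prove that a torsion-free
discrete subgroup of $\PU(n,1)$, $n\geq2$, is geometrically finite with
connected domain of discontinuity as soon as one boundary component of
its quotient is compact, or more generally has a collar of finite
volume. This extends a theorem of Burns to the open case of dimension
$2$.
\end{abstract}

\section{Introduction}

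This paper is about two questions which arise when the counting
problems of Parkkonen and Paulin \cite{PP1} are posed for discrete
groups that are not lattices. How fast can such a group grow? When does
it have the finiteness properties that counting requires? We disprove a
conjecture of Yue on the first question, and we prove the missing case
of a theorem of Burns on the second one.

Let $q=-z_0\overline{z_2}-z_2\overline{z_0}+|z_1|^2$. Its negative cone
in $\mathbb P_2(\CC)$ is the complex hyperbolic plane $\hdc$, with
sectional curvature in $[-4,-1]$ and group of holomorphic isometries
$\PSU_q\simeq\PU(2,1)$. The boundary of $\hdc$ minus $\infty=[1:0:0]$
is the Heisenberg group $\Heis_3$, which has Hausdorff dimension $4$
for the Cygan distance $d_{\rm Cyg}$. A {\it chain} is the boundary of
a complex geodesic line. Let $K$ be an imaginary quadratic field. A
chain is {\it arithmetic} if its stabiliser in the Picard modular group
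$\PSU_q(\OK)$ has finite covolume on this line. A point of
$\PSU_q(\OK)\cdot\infty$ may be written $[a:\alpha:c]$ with
$a,\alpha,c$ generating $\OK$, and its {\it height} is $|c|^2$.
Parkkonen and Paulin prove that, modulo the stabiliser of $\infty$, the
number of these points with height at most $s$ grows like $s^2$, and
the number of chains with diameter at least $\epsilon$ in an arithmetic
orbit grows like $\epsilon^{-4}$.

For a convex cocompact subgroup $\Ga$ of $\PU(n,1)$, the role of this
exponent $4$ is played by the critical exponent $\delta_\Ga$, which is
the Hausdorff dimension of the limit set for the Cygan distance. In
real hyperbolic spaces, convex cocompact groups that are not lattices
may have a critical exponent arbitrarily close to the maximal one. In
quaternionic and octonionic hyperbolic spaces, Corlette \cite{Cor}
deduced from property (T) that there is a gap. The group $\PU(n,1)$
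does not have property (T), and it has discrete subgroups of infinite
covolume with critical exponent equal or close to $2n$ (see \cite{DL}),
but the known ones are not convex cocompact. {\it Yue's gap conjecture}
(\cite{Yue}, see the list of conjectures in \cite{Kap}) states that a
torsion-free convex cocompact subgroup of $\PU(n,1)$ is either a
uniform lattice or satisfies $\delta_\Ga\leq 2n-1$. The number $2n-1$
is the Cygan dimension of a smooth hypersurface.

Our main result (see Section \ref{sect:schottky}) shows that this fails
for $n=2$, even for groups whose limit set is a Cantor set, and inside
every lattice.

\begin{theo}\label{theo:main}
Every lattice of $\PU(2,1)$ contains a convex cocompact free subgroup
$\Ga$ with $\delta_\Ga>3.19$.
\end{theo}

In Section \ref{sect:counting}, we apply this to the Picard modular
groups.

\begin{theo}\label{theo:count}
For every $K$, there exist $\delta>3.19$ and a convex cocompact free
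subgroup $\Ga$ of $\PSU_q(\OK)$, whose limit set is a Cantor subset of
$\Heis_3$ of Cygan dimension $\delta$, with the following property. For
every arithmetic chain $C_0$, there exist $c_1,c_2>0$ such that, as
$s\to+\infty$ and $\epsilon\to0$,
\begin{align*}
\card\{z\in\Ga\cdot\infty\;:\;\operatorname{height}(z)\leq s\}
&\sim c_1\,s^{\delta/2}\,,\\
\card\{C\in\Ga\cdot C_0\;:\;\operatorname{diam}_{d_{\rm Cyg}}C\geq
\epsilon\}&\sim c_2\,\epsilon^{-\delta}\,.
\end{align*}
\end{theo}

The examples come from a tree of complex geodesic lines meeting
orthogonally, that is, from a family of linked chains. In Section
\ref{sect:chains}, we show by a Klein combination argument that the
corresponding group is convex cocompact when the crossing points on
each line are the centres of disjoint discs of area $\pi$. Since
$6\pi<19$, such discs can cover $12/13$ of each line. In Section
\ref{sect:measure}, we compute the Rayleigh quotient of a test function
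and obtain $\delta_\Ga\geq2+\sqrt{23}/4$. The passage to subgroups of a
given lattice follows an idea of Bowen \cite{Bowen}, with a cut-off to
deal with the cusps. Our counterexamples are in dimension $2$ only. We
do not know whether Yue's bound holds for some $n\geq3$, nor whether
there is a smaller gap for $n=2$.

\medskip
Our next result shows that another consequence of property (T) does
survive. Let $\Ga$ be a nonelementary torsion-free discrete subgroup of
$\PU(n,1)$, with domain of discontinuity $\Omega\Ga$. Let
$M=\Ga\bs\hnc$ and let $\rho$ be the distance to the convex core of
$M$. The connected components of $\{\rho>0\}$ correspond to those of
$\Ga\bs\Omega\Ga$. The {\it collar} of such a component $E$ is
$E\cap\{1\leq\rho\leq2\}$.

\begin{theo}\label{theo:burns}
Let $n\geq2$. Assume that one collar has finite volume $v$, which is
the case if $\Ga\bs\Omega\Ga$ has a compact component. Then $\Ga$ is
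geometrically finite, $\Omega\Ga$ is connected, and
$\Vol(\{\rho\leq1\})\leq c_n\,v$, where $c_n$ depends only on $n$.
\end{theo}

In particular, the Bowen-Margulis measure of such a group is finite
\cite{CI}, as the geometric counting theorem of \cite{PP1,PP2}
requires. For a compact component and $n\geq3$, the geometric
finiteness is due to Burns, with a proof published by Napier and
Ramachandran \cite{NR}. That proof uses the embeddability of strictly
pseudoconvex CR manifolds, which fails in real dimension $3$ (see also
\cite{MD}). For $n=2$, Ramachandran treated the case of positive
injectivity radius in an appendix to \cite{Kap}. The general case is
recorded as open in \cite{Kap}, together with a conjectural extension
to boundary components with cusps. Our proof, in Section
\ref{sect:finiteness}, is the same in all dimensions. It uses the
integration by parts of Donnelly and Fefferman \cite{DF} and Gromov
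\cite{Gro}, with a weight which vanishes on the convex core. This may be
seen as a version of the K\"ahler Reilly formula of \cite{Wang}.

\section{Critical exponents and geometric counting}
\label{sect:geometry}

In this Section, we fix the notation and state the two results that we
use for Theorems \ref{theo:main} and \ref{theo:count}.

Let $\Ga$ be a discrete subgroup of $\PU(n,1)$ and $o\in\hnc$. We
denote by $\Lambda\Ga$ the limit set, by $\mathcal C\Lambda\Ga$ its
convex hull, and by
$$
\delta_\Ga=\limsup_{t\to+\infty}\frac1t\ln
\card\{\ga\in\Ga:d(o,\ga o)\leq t\}
$$
the critical exponent. The group $\Ga$ is {\it convex cocompact} if it
is finitely generated and $\ga\mapsto\ga o$ is a quasi-isometric
embedding. When $\Ga$ is nonelementary, this is equivalent to the
compactness of $\Ga\bs\mathcal C\Lambda\Ga$. The limit set is then
homeomorphic to the Gromov boundary of $\Ga$, and its Cygan dimension
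is $\delta_\Ga$ (see \cite{Cor,CI}).

If $\Ga$ is torsion-free, let $\lambda_0(\Ga)$ be the infimum of the
{\it Rayleigh quotients}
$$
\Ray(f)=\int|\nabla f|^2\dvol\;\Big/\int f^2\dvol
$$
of the nonzero compactly supported Lipschitz functions $f$ on
$\Ga\bs\hnc$. The following formula extends results of Elstrodt,
Patterson and Sullivan.

\begin{theo}[Corlette {\cite[\S4]{Cor}}]\label{theo:spectrum}
Let $\Ga$ be a torsion-free discrete subgroup of $\PU(2,1)$. Then
$\lambda_0(\Ga)=4$ if $\delta_\Ga\leq2$, and
$\lambda_0(\Ga)=\delta_\Ga(4-\delta_\Ga)$ otherwise.
\end{theo}

We denote by $\Ga_D$ the stabiliser in $\Ga$ of a subset $D$.

\begin{theo}[Parkkonen-Paulin]\label{theo:perp}
Let $\Ga$ be nonelementary, torsion-free and convex cocompact. Let
$D^\pm$ be nonempty proper closed convex subsets of $\hnc$ with locally
finite $\Ga$-orbits, such that
$\Lambda\Ga\not\subset\partial_\infty D^\pm$. Then there is $c>0$ such
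that the number of $[\ga]\in\Ga_{D^-}\bs\Ga/\Ga_{D^+}$ for which $D^-$
and $\ga D^+$ have a common perpendicular of length at most $t$ is
equivalent to $c\,e^{\delta_\Ga t}$ as $t\to+\infty$.
\end{theo}

This is a special case of \cite[Theo.~7]{PP1}, whose hypothesis is that
the Bowen-Margulis and skinning measures are nonzero and finite. They
are nonzero and locally finite here, and the first one has compact
support. The skinning measure of $D^\pm$ is carried by the normal
vectors pointing to some $\xi\in\Lambda\Ga$. The origin of such a
vector is at bounded distance from the ray joining a fixed point of
$D^\pm$ to $\xi$, hence from $\mathcal C\Lambda\Ga$. So the skinning
measures also have compact support.

\section{Complex hyperbolic geometry and linked chains}
\label{sect:chains}

In Sections \ref{sect:chains} and \ref{sect:measure}, we use the ball
model $\hdc=\{Z=(z,w)\in\CC^2:|Z|<1\}$, with metric
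$$
ds^2=\frac{|dZ|^2}{1-|Z|^2}+\frac{|dZ\cdot\overline Z|^2}{(1-|Z|^2)^2}\,.
$$
We identify the complex geodesic line $L=\{w=0\}$, which has curvature
$-4$, with the unit disc. The closest point projection on $L$ is the
$1$-Lipschitz map $\pr(z,w)=z$. The group $\SU(1,1)$ acts faithfully
and isometrically on $\hdc$ by
$$
(z,w)\mapsto\Big(\frac{az+b}{\bar bz+\bar a},\;
\frac{w}{\bar bz+\bar a}\Big)\,,\qquad |a|^2-|b|^2=1\,.
$$
This action commutes with $\pr$ and preserves the function
$|w|^2/(1-|z|^2)$.

Let $\sigma$ be the isometric involution $(z,w)\mapsto(w,z)$. The lines
$L$ and $\sigma L$ meet orthogonally at the origin, and their chains
form a Hopf link. Let
$$
U=\{(z,w)\in\hdc:|z|<|w|\}\quad\text{and}\quad
D=\{z\in L:|z|^2\leq1/2\}\,.
$$
Then $\sigma$ preserves $\partial U=\{|z|=|w|\}$ and exchanges $U$ with
the complement of $\overline U$. We have $\pr(\overline U)\subset D$.
The disc $D$ has area $\pi$, and its radius $r_0$ satisfies
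$\cosh 2r_0=3$.

A {\it packing} is a pair $(H,V)$, where $H$ is a torsion-free convex
cocompact subgroup of $\SU(1,1)$ and $V\subset L$ is a union of $k\geq1$
orbits of $H$, such that for some $\eta>0$ we have
$d(v,v')\geq2r_0+\eta$ for all distinct $v,v'\in V$. Since $H$ acts
freely on $L$, we may choose $g_v\in\SU(1,1)$ with $g_v(0)=v$ and
$g_{hv}=hg_v$ for all $v\in V$ and $h\in H$. Let
$$
\sigma_v=g_v\,\sigma\,g_v^{-1},\qquad U_v=g_vU,\qquad D_v=g_vD,\qquad
\F=\hdc-\bigcup_{v\in V}U_v\,.
$$
The closed set $\F$ is $H$-invariant and contains $L$. For $v\neq v'$,
projecting to $L$ gives
\begin{equation}\label{eq:walls}
d(\overline{U_v},\overline{U_{v'}})\geq d(v,v')-2r_0\geq
\max\{\eta,\;c\,d(v,v')\}\,,\quad\text{where }c=\frac{\eta}{2r_0+\eta}\,.
\end{equation}
We denote by $R$ the group generated by the $\sigma_v$, and by
$\Ga(H,V)$ the group generated by $R$ and $H$.

\begin{prop}\label{prop:pingpong}
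(1) The group $\Ga(H,V)=R\rtimes H$ is the free product of $H$ and of
$k$ groups of order $2$, and it is convex cocompact.

(2) The sets $\ga\F$ for $\ga\in R$ cover $\hdc$. If $\ga\in R$ is
nontrivial and $\ga\F$ meets $\F$, then $\ga=\sigma_v$ for some $v$,
and the intersection is $\partial U_v$.
\end{prop}

\dem Every element of the abstract free product is written uniquely as
$\ga=\sigma_{v_1}\cdots\sigma_{v_m}h$, with $h\in H$ and
$v_i\neq v_{i+1}$. Assume that $m\geq1$. Let $\ga_0=\mathrm{id}$,
$\ga_i=\sigma_{v_1}\cdots\sigma_{v_i}$ and
$A_i=\ga_{i-1}\overline{U_{v_i}}$. Since
$\sigma_{v_i}\overline{U_{v_{i+1}}}\subset U_{v_i}$, the set $A_{i+1}$
lies in the interior of $A_i$. Furthermore $\ga\F\subset A_m$. Hence
$\ga\F\subset\overline{U_{v_1}}$, and $\ga\F\subset U_{v_1}$ if
$m\geq2$. This proves that $\ga$ acts nontrivially, and gives the
second claim of (2).

Let $p$ be a point at distance less than $\eta$ from $\F$. If
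$p\notin\F$, then $p\in U_v$ for some $v$, and
$d(p,\partial U_v)<\eta$. Hence $\sigma_vp$ is outside $U_v$ and at
distance less than $\eta$ from $\partial U_v$. By Equation
\eqref{eq:walls}, it belongs to $\F$. Thus $R\F$ contains its open
$\eta$-neighbourhood, and so $R\F=\hdc$.

Now fix $o\in L$. The segment $[o,\ga o]$ meets
$\partial A_1,\dots,\partial A_m$ in this order. We have
$\partial A_i=\ga_i\,\partial U_{v_i}$ and
$\partial A_{i+1}=\ga_i\,\partial U_{v_{i+1}}$. Equation
\eqref{eq:walls}, and the projection to $L$ for the first and last
pieces, give
$$
d(o,\ga o)\geq c\,\ell-2r_0\,,\quad\text{where}\quad
\ell=d(o,v_1)+\sum_{i=1}^{m-1}d(v_i,v_{i+1})+d(v_m,ho)\,.
$$
Write $v_i=h_iu_i$, with $h_i\in H$ and $u_i$ in a fixed set of $k$
representatives of $H\bs V$. Then
$\ga=h_1\sigma_{u_1}(h_1^{-1}h_2)\sigma_{u_2}\cdots
\sigma_{u_m}(h_m^{-1}h)$. Since $H$ is convex cocompact and
$(m-1)\eta\leq\ell$, the word length of $\ga$ is
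$\operatorname{O}(\ell+1)$. Together with the case $m=0$, this proves
that the orbit map is a quasi-isometric embedding. \cqfd

We denote by $\Ga^+(H,V)$ the kernel of the morphism
$\Ga(H,V)\to\ZZ/2\ZZ$ which is trivial on $H$ and nontrivial on each
$\sigma_v$. It is torsion-free and convex cocompact.

\begin{lemm}\label{lem:nineteen}
There is a packing $(H,V)$ such that $H\bs L$ is compact, with area
$\frac{13}{12}\,\pi k$.
\end{lemm}

\dem Multiply the distance of $L$ by $2$, so that its curvature becomes
$-1$, and tile it by regular $19$-gons with angles $2\pi/3$. A tile has
area $17\pi-\frac{38\pi}3=\frac{13\pi}{3}$, and its inradius $r$
satisfies
$$
\cosh r=\frac{\cos(\pi/3)}{\sin(\pi/19)}>\frac{19}{2\pi}>3=\cosh2r_0\,.
$$
In the original metric, a tile hence has area $\frac{13\pi}{12}$ and
inradius greater than $r_0$. Let $V$ be the set of centres of the
tiles. By Selberg's lemma, the stabiliser of the tiling in $\SU(1,1)$
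has a torsion-free subgroup $H$ of finite index. \cqfd

\section{Measure computations in the complex hyperbolic plane}
\label{sect:measure}

In this Section, $(H,V)$ is a packing with $H\bs L$ compact, and we
define $\kappa>0$ by $\Area(H\bs L)=(1+\kappa)\,\pi k$. We estimate the
critical exponent of $\Ga^+=\Ga^+(H,V)$.

Let $x=|z|^2$ and $y=|w|^2$. The volume form of $\hdc$ is
$(1-x-y)^{-3}$ times the Euclidean one, and a real function $f$ of
$(x,y)$ satisfies
\begin{equation}\label{eq:grad}
|\nabla f|^2=4(1-x-y)\big(xf_x^2+yf_y^2-(xf_x+yf_y)^2\big)\,.
\end{equation}
The set $\F$ is the union of $\F_0=\pr^{-1}(L-\bigcup_vD_v)$ and of the
sets $g_vQ$, where
$$
Q=\{(z,w)\in\hdc:y\leq x\leq1/2\}
$$
is one half of a bidisc. We define an $H$-invariant function
$P:\F\to[0,1[$ by
$$
P=\frac{y}{1-x}\ \text{ on }\F_0\,,\qquad P\circ g_v=4xy\ \text{ on }Q\,.
$$
The two expressions agree when $x=1/2$, and the function $4xy$ is
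$\sigma$-invariant. By Proposition \ref{prop:pingpong} (2), $P$ extends
to a $\Ga(H,V)$-invariant function on $\hdc$. Near $\partial U_v$, the
extension is still given by $P\circ g_v=4xy$, so it is locally
Lipschitz. For $t<1$, the set $\{P\leq t\}$ is compact modulo $\Ga^+$,
since $4xy\leq t$ implies that $x+y\leq(1+\sqrt t)/2$ on $Q$.

\begin{lemm}\label{lem:comput}
Let $\psi$ be a nonnegative Borel function on $[0,1[$.

(i) On $\F_0$, we have $|\nabla P|^2=4P(1-P)^2$, and
$$
\int_{H\bs\F_0}\psi(P)\dvol=\pi^2k\,\kappa\int_0^1
\frac{\psi(t)}{(1-t)^3}\,dt\,.
$$

(ii) On $Q$, the function $P=4xy$ satisfies
$|\nabla P|^2\leq4P(1-P)^2$, and
$$
\int_Q\psi(P)\,|\nabla P|^2\dvol=4\pi^2\int_0^1\psi(t)\,t\,dt\,.
$$
\end{lemm}

\dem (i) We have $1-x-y=(1-x)(1-P)$, and the last factor in Equation
\eqref{eq:grad} is $P(1-P)/(1-x)$. This gives the first claim. After
integration over the argument of $w$, the volume form is
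$\pi(1-P)^{-3}\,dP$ times the area form of $L$. The area of
$H\bs(L-\bigcup_vD_v)$ is $\kappa\pi k$, and the second claim follows.

(ii) Let $S=x+y$. Since $xP_x=yP_y=P$, Equation \eqref{eq:grad} gives
$$
|\nabla P|^2=16\,P\,(1-S)(S-P)\leq4P(1-P)^2\,.
$$
After integration over the arguments of $z$ and $w$, the volume form is
$\pi^2(1-S)^{-3}dx\,dy$. In the coordinates $(P,x)$, we have
$dx\,dy=dP\,dx/(4x)$, and $x$ ranges over $[\sqrt P/2,1/2]$. For fixed
$P$, the operator $x\frac{d}{dx}$ exchanges $S$ and $x-y$, and
$(x-y)^2=S^2-P$. Therefore
$$
x\,\frac{d}{dx}\Big(\frac{x-y}{1-S}\Big)=\frac{S-P}{(1-S)^2}\,.
$$
The function $\frac{x-y}{1-S}$ equals $0$ at $x=\sqrt P/2$ and $1$ at
$x=1/2$. Thus
$$
\int_Q\psi(P)|\nabla P|^2\dvol=\pi^2\int_0^1 4P\,\psi(P)
\int_{\sqrt P/2}^{1/2}\frac{S-P}{(1-S)^2}\,\frac{dx}{x}\,dP
=4\pi^2\int_0^1\psi(P)\,P\,dP\,.
$$
\cqfd

\begin{prop}\label{prop:rayleigh}
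For every nonzero compactly supported Lipschitz function $\phi$ on
$[1,+\infty[$, we have
$$
\lambda_0(\Ga^+)\leq
\frac{\int_1^\infty4t(t-1)\,\phi'(t)^2\,(1+\kappa t)\,dt}
{\int_1^\infty\phi(t)^2\,(1+\kappa t)\,dt}\,.
$$
\end{prop}

\dem Let $T=1/(1-P)$, so that $dT=T^2dP$. By Lemma \ref{lem:comput}
(i), we have $|\nabla T|^2=4T(T-1)$ on $\F_0$, and $T$ maps the volume
of $H\bs\F_0$ to the measure $\pi^2k\,\kappa\,t\,dt$. By Lemma
\ref{lem:comput} (ii), $T$ maps the measure $|\nabla T|^2\dvol$ on $Q$
to $4\pi^2t(t-1)\,dt$. Since $|\nabla T|^2\leq4T(T-1)$ on $Q$, it maps
the volume of $Q$ to a measure which is at least $\pi^2dt$.

Up to a null set, $\Ga^+\bs\hdc$ consists of two copies of $H\bs\F$,
and $H\bs\F$ consists of $H\bs\F_0$ and $k$ copies of $Q$. The
compactly supported Lipschitz function $f=\phi\circ T$ on
$\Ga^+\bs\hdc$ hence satisfies
\begin{align*}
\int|\nabla f|^2\dvol&=2\pi^2k\int_1^\infty
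4t(t-1)\,\phi'(t)^2(1+\kappa t)\,dt\,,\\
\int f^2\dvol&\geq2\pi^2k\int_1^\infty\phi(t)^2(1+\kappa t)\,dt\,.
\end{align*}
The result follows. \cqfd

\begin{coro}\label{coro:example}
For the packing of Lemma \ref{lem:nineteen}, we have
$\lambda_0(\Ga^+)\leq\frac{41}{16}$ and
$$
\delta_{\Ga^+}\geq2+\frac{\sqrt{23}}4=3.1989\dots
$$
\end{coro}

\dem Here $\kappa=1/12$. We apply Proposition \ref{prop:rayleigh} to
$\max\{(t+2)^{-3/2}-\epsilon,\,0\}$ and let $\epsilon$ tend to $0$.
With $u=t+2$, we have $1+\kappa t=(u+10)/12$. Up to the common factor
$1/12$, the denominator and the numerator converge to
$$
\int_3^\infty\frac{u+10}{u^3}\,du=\frac89
$$
and
$$
9\int_3^\infty\frac{u^3+5u^2-44u+60}{u^5}\,du
=9\Big(\frac13+\frac5{18}-\frac{44}{81}+\frac5{27}\Big)=\frac{41}{18}\,.
$$
Hence $\lambda_0(\Ga^+)\leq41/16$. By Theorem \ref{theo:spectrum}, we
have $\delta_{\Ga^+}>2$ and
$(\delta_{\Ga^+}-2)^2=4-\lambda_0(\Ga^+)\geq23/16$. \cqfd

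The group $\Ga^+$ is torsion-free and convex cocompact. It is not a
lattice, since $H\bs\F_0$ has infinite volume by Lemma \ref{lem:comput}
(i). It is therefore already a counterexample to Yue's conjecture.

\section{Free subgroups of lattices}
\label{sect:schottky}

In this Section, we prove Theorem \ref{theo:main}. We first replace
$\Ga^+$ by a free group.

\begin{lemm}\label{lem:free}
There is a convex cocompact free subgroup $F$ of $\PU(2,1)$ with
$\delta_F>3.19$.
\end{lemm}

\dem Let $(H,V)$ be as in Lemma \ref{lem:nineteen}. Choose a surjective
morphism $\tau:H\to\ZZ$, and extend it to $\Ga(H,V)$ by
$\tau(\sigma_v)=0$. Let $N=\Ga^+\cap\ker\tau$. Then $N\bs\hdc$ is an
infinite cyclic cover of $\Ga^+\bs\hdc$. It carries a smooth function
$\theta$ which increases by $1$ under a generator of the covering
group. Lift a test function $f$ from $\Ga^+\bs\hdc$, and multiply it by
$\max\{1-|\theta|/j,\,0\}$. The Rayleigh quotient of the result tends
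to $\Ray(f)$ as $j\to+\infty$. Hence $\lambda_0(N)\leq41/16$.

The group $H\cap\ker\tau$ is free, being the fundamental group of a
noncompact surface. It is an increasing union of finitely generated
subgroups $H_j$. These are convex cocompact, since they are Fuchsian
groups without parabolic elements. Write $V=\{v_1,v_2,\dots\}$ and let
$V_j=H_j\{v_1,\dots,v_j\}$. Keeping the same elements $g_v$, the group
$N$ is the increasing union of the groups $F_j=\Ga^+(H_j,V_j)$. They
are convex cocompact by Proposition \ref{prop:pingpong}, and free by
Kurosh's theorem. Every compact connected submanifold of $N\bs\hdc$ has
finitely generated fundamental group, hence lifts isometrically to
$F_j\bs\hdc$ for $j$ large. Thus
$\limsup\lambda_0(F_j)\leq41/16$, and we conclude by Theorem
\ref{theo:spectrum}. \cqfd

Theorem \ref{theo:main} follows from Lemma \ref{lem:free} and the next
result. The construction of the graph $Z$ in its proof is the one used
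by Bowen \cite{Bowen}, who treats uniform lattices and real hyperbolic
lattices. The cut-off in Step 2 allows us to treat all lattices.

\begin{prop}\label{prop:transplant}
Let $\Ga_0$ be a lattice of $G=\PU(2,1)$, let $F$ be a convex cocompact
free subgroup of $G$, and let $2<\delta'<\delta_F$. Then $\Ga_0$
contains a convex cocompact free subgroup with critical exponent
greater than $\delta'$.
\end{prop}

\dem Fix a basis of $F$, with word length $|\cdot|$, and let $Y$ be the
corresponding bouquet of circles of length $1$. Fix $\delta''$ with
$\delta'<\delta''<\delta_F$. Let $\epsilon>0$ and let $B$ be a
neighbourhood of the identity in $G$, both to be chosen later.

\medskip\noindent{\bf Step 1: a finite graph.} Let $\mu$ be the
invariant probability measure on $\Ga_0\bs G$. Choose a Borel partition
$X_0,X_1,\dots,X_m$ of $\Ga_0\bs G$, with $\mu(X_0)<\epsilon$ and
$X_i\subset\xi_iB$ for some $\xi_i\in\Ga_0\bs G$ when $i\geq1$. For $s$
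in the basis, the numbers $a_i=\mu(X_i)$ and
$a^s_{ij}=\mu(X_i\cap X_js^{-1})$ solve the linear system
$$
\sum_ja_{ij}^s=a_i=\sum_ja^s_{ji}\,.
$$
This system has integer coefficients, so it has arbitrarily close
rational solutions with the same vanishing coordinates. After scaling
one of them, we may assume that the $a_i$ and $a^s_{ij}$ are
nonnegative integers, and that $a_0<\epsilon\nu$ where $\nu=\sum_ia_i$.
There is then a covering $Z\to Y$ of degree $\nu$, possibly
disconnected, with $a_i$ vertices of type $i$ and $a_{ij}^s$ edges
labelled $s$ from type $i$ to type $j$. Let $Z_0$ be the set of
vertices of type $0$, and let $Z'$ be the subgraph spanned by the other
vertices.

If $e$ is an edge of $Z'$ labelled $s$ from type $i$ to type $j$, then
$X_is$ meets $X_j$. Hence there is $g_e\in BsB^{-1}$ with
$\xi_ig_e=\xi_j$. We assign $g_e^{-1}$ to the opposite edge. Let $W$ be
a component of $Z'$, with a base vertex of type $i$. Reading the labels
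identifies $\pi_1(W)$ with a finitely generated subgroup $F_W$ of $F$.
Multiplying the elements $g_e$ along loops defines a morphism
$\varphi:F_W\to G$. Its image fixes $\xi_i$, hence lies in a conjugate
of $\Ga_0$.

\medskip\noindent{\bf Step 2: choice of the component.} We prove that
if $\epsilon$ is small enough, independently of $B$, then
$\delta_{F_W}>\delta''$ for some $W$.

Let $M=F\bs\hdc$. By Theorem \ref{theo:spectrum}, there is a test
function $f$ on $M$ with $\Ray(f)<\delta''(4-\delta'')$. Fix a locally
Lipschitz map $M\to Y$ inducing the identity of $F$. Let $M_Z\to M$ be
the pullback of the covering $Z\to Y$, with its natural map
$p:M_Z\to Z$. Let $\chi:Z\to[0,1]$ be a $1$-Lipschitz function, equal
to $0$ where $d(\cdot,Z_0)\leq2$ and to $1$ where $d(\cdot,Z_0)\geq3$.
It is identically $1$ outside $\operatorname{O}(\epsilon\nu)$ edges.
The product $\tilde f$ of $\chi\circ p$ and of the lift of $f$ hence
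satisfies
$$
\int\tilde f^2=\nu\Big(\int f^2+\operatorname{O}(\epsilon)\Big)\,,\qquad
\int|\nabla\tilde f|^2=\nu\Big(\int|\nabla f|^2+
\operatorname{O}(\epsilon)\Big)\,,
$$
with constants depending only on $f$ and on the map $M\to Y$. The
support of $\tilde f$ lies in the interior of $p^{-1}(Z')$. For
$\epsilon$ small, there is therefore a component $W$ such that the
restriction of $\tilde f$ to $p^{-1}(W)$ is nonzero, with Rayleigh
quotient less than $\delta''(4-\delta'')$. The graph $W$ embeds in the
covering of $Y$ with fundamental group $F_W$. So this restriction is a
test function on $F_W\bs\hdc$, and Theorem \ref{theo:spectrum} proves
the claim.

\medskip\noindent{\bf Step 3: control of the perturbation.} We prove
that for every $\eta>0$, if $B$ is small enough, there is $C$ such that
for all $\ga\in F_W$,
\begin{equation}\label{eq:perturb}
|\,d(o,\varphi(\ga)o)-d(o,\ga o)\,|\leq\eta\,|\ga|+C\,.
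\end{equation}

The reduced word of $\ga$ labels a loop in $W$. Cut it into $r$ blocks
of length $\ell$ and a shorter remainder. For $0\leq j\leq r$, let
$p_j$ be the image of $o$ by the product of the first $j$ blocks, and
let $p'_j$ be its image by the product of the corresponding elements
$g_e$. Since $F$ is convex cocompact, the Gromov products
$(p_{j-1}|p_{j+1})_{p_j}$ are bounded by a constant $A$ depending only
on $F$ and $o$, and $d(p_j,p_{j+1})$ tends uniformly to $+\infty$ with
$\ell$. Given $\ell$, we choose $B$ so small that
$|d(p'_i,p'_j)-d(p_i,p_j)|\leq1$ whenever $|i-j|\leq2$. The Gromov
products of the second sequence are then at most $A+2$.

Let $A'=A+2+b$, where $b$ is the hyperbolicity constant of $\hdc$ for
Gromov products. For $\ell$ large, all consecutive distances exceed
$2A'$. By induction on $j$, the hyperbolicity inequality gives
$(p_0|p_{j+1})_{p_j}\leq A'$, and similarly for the $p'_j$. Hence
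$d(p_0,p_r)$ and $d(p'_0,p'_r)$ both differ from
$\sum_jd(p_j,p_{j+1})$ by at most $(2A'+1)r$. We have
$r\leq|\ga|/\ell$, and the remainder contributes
$\operatorname{O}(\ell)$. Equation \eqref{eq:perturb} follows by taking
$\ell$ large.

\medskip
To conclude, let $C_F$ be such that
$|\ga|\leq C_F\,(d(o,\ga o)+1)$ for all $\ga\in F$. Choose $\epsilon$
by Step 2, then $\eta$ with $C_F\eta<1$ and
$\delta''/(1+C_F\eta)>\delta'$, then $B$ by Step 3. Finitely generated
subgroups of free groups are undistorted, so $F_W$ is convex cocompact.
By Equation \eqref{eq:perturb}, the map $\ga\mapsto\varphi(\ga)o$ is a
quasi-isometric embedding of $F_W$. In particular, $\varphi$ is
injective. Its image is free and convex cocompact, with critical
exponent at least $\delta_{F_W}/(1+C_F\eta)>\delta'$. A conjugate of it
lies in $\Ga_0$. \cqfd

\section{Counting rational points and chains in thin orbits}
\label{sect:counting}

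\noindent{\bf Proof of Theorem \ref{theo:count}. } Let $\Ga$ be given
by Theorem \ref{theo:main} for the lattice $\PSU_q(\OK)$, and let
$\delta=\delta_\Ga$. A geodesic ray ending in $\Lambda\Ga$ has bounded
image in $\Ga\bs\hdc$, whereas a ray ending at $\infty$ goes into a
cusp of $\PSU_q(\OK)\bs\hdc$. Hence $\infty\notin\Lambda\Ga$, and the
stabiliser of $\infty$ in $\Ga$ is trivial. The limit set is thus a
Cantor subset of $\Heis_3$ with Cygan dimension $\delta$. It is not
contained in a chain, since $\delta>2$.

Let $D^-$ be a horoball centred at $\infty$. Let $D^+$ be either $D^-$
or the complex geodesic line bounded by $C_0$. The orbits of $D^\pm$
under $\PSU_q(\OK)$ are locally finite, hence so are their orbits under
$\Ga$, and Theorem \ref{theo:perp} applies.

Fix $o\in D^+$. Since $\infty\notin\Lambda\Ga$, all the geodesic
segments or rays from $\Ga o$ to $D^-\cup\{\infty\}$ meet a fixed
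compact set. By convexity and local finiteness, all but finitely many
of the sets $\ga D^+$ therefore have a common perpendicular with $D^-$.
By \cite[\S5 and \S7]{PP1}, its length is, up to an additive constant,
$\frac12\ln\operatorname{height}(\ga\cdot\infty)$ in the first case,
and $-\ln\operatorname{diam}_{d_{\rm Cyg}}(\ga C_0)$ in the second one.
Both formulas now follow from Theorem \ref{theo:perp}. \cqfd

\section{Geometric finiteness in complex hyperbolic spaces}
\label{sect:finiteness}

In this Section, $n\geq2$. Let $\Ga$ be a torsion-free discrete
subgroup of $\PU(n,1)$, let $\mathcal C$ be a nonempty closed convex
$\Ga$-invariant subset of $\hnc$, and let $\rho$ be the function
induced on $M=\Ga\bs\hnc$ by the distance to $\mathcal C$. We denote by
$g$, $J$ and $\omega$ the metric, complex structure and K\"ahler form,
by $\|\cdot\|$ the $L^2$ norm, and by $c$ various constants depending
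only on $n$.

\begin{prop}\label{prop:poincare}
Let $\alpha$ be a closed $L^2$ one-form on $M$ which vanishes on
$\{\rho<1\}$. Then $\alpha=du$ for some $u\in L^2(M)$ with
$\|u\|\leq c\,\|\alpha\|$.
\end{prop}

\dem On $\{\rho>0\}$, the function $\rho$ has a locally Lipschitz
gradient of norm $1$. Since the curvature is at most $-1$, it satisfies
$\nabla^2\rho\geq\tanh\rho\;(g-d\rho\otimes d\rho)$ almost everywhere
(see \cite{Wal,PP3}). Let $\chi$ be a smooth convex function on
$\mathbb R$, with $\chi=0$ on $]-\infty,1/2]$ and $\chi'=1$ on
$[1,+\infty[$. Let $\psi=\chi\circ\rho$ and $W=\chi'\circ\rho$, so that
$|d\psi|=W\leq1$.

For a real one-form $\beta$, let $\beta^c=-\beta\circ J$, and let
$d^c\psi=(d\psi)^c$. For every tangent vector $X$, we have
$$
dd^c\psi(X,JX)=\nabla^2\psi(X,X)+\nabla^2\psi(JX,JX)
$$
and $d\rho(X)^2+d\rho(JX)^2\leq|X|^2$. Hence
$dd^c\psi\geq\tanh(1/2)\,W\omega$ almost everywhere.

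Let $\beta$ be smooth with compact support. The $(1,1)$-form
$\beta\wedge\beta^c$ is nonnegative, and
$\beta\wedge\beta^c\wedge\omega^{n-1}=(n-1)!\,|\beta|^2\dvol$. By
Stokes' formula, which applies since $d^c\psi$ is locally Lipschitz,
\begin{align*}
\int W|\beta|^2\dvol
&\leq c\int dd^c\psi\wedge\beta\wedge\beta^c\wedge\omega^{n-2}
=c\int d^c\psi\wedge d(\beta\wedge\beta^c)\wedge\omega^{n-2}\\
&\leq c\,\Big(\int W|\beta|^2\dvol\Big)^{1/2}
\big(\|d\beta\|+\|d\beta^c\|\big)\,.
\end{align*}
This is where $n\geq2$ is used. As $M$ is K\"ahler, the Hodge Laplacian
commutes with $\beta\mapsto\beta^c$. Therefore
$\|d\beta^c\|^2\leq\|d\beta\|^2+\|d^*\beta\|^2$, and
\begin{equation}\label{eq:apriori}
\int W|\beta|^2\dvol\leq c\,\big(\|d\beta\|^2+\|d^*\beta\|^2\big)\,.
\end{equation}
Since $M$ is complete, the smooth compactly supported forms are dense
for the graph norm (see \cite[Ch.~VIII, \S3]{Dem}). So Equation
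\eqref{eq:apriori} holds whenever $\beta$, $d\beta$ and $d^*\beta$ are
in $L^2$.

We conclude by H\"ormander's duality argument. Let $\beta$ be smooth
with compact support, and let $\beta_1$ be its orthogonal projection on
the space of closed $L^2$ one-forms. The form $\beta-\beta_1$ is
orthogonal to $dC_c^\infty(M)$, so $d^*\beta_1=d^*\beta$. The form
$\alpha$ is closed and vanishes where $W\neq1$. By Equation
\eqref{eq:apriori} applied to $\beta_1$,
$$
|\langle\alpha,\beta\rangle|=|\langle\alpha,\beta_1\rangle|\leq
\|\alpha\|\Big(\int W|\beta_1|^2\dvol\Big)^{1/2}\leq
c\,\|\alpha\|\,\|d^*\beta\|\,.
$$
By the theorems of Hahn-Banach and Riesz, there is $u\in L^2(M)$ with
$\|u\|\leq c\,\|\alpha\|$ and
$\langle u,d^*\beta\rangle=\langle\alpha,\beta\rangle$ for all such
$\beta$. This means that $du=\alpha$. \cqfd

\noindent{\bf Proof of Theorem \ref{theo:burns}. } Let
$\mathcal C=\mathcal C\Lambda\Ga$. The geodesic rays normal to
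$\mathcal C$ give a $\Ga$-equivariant homeomorphism from
$\hnc-\mathcal C$ to $\Omega\Ga\times\,]0,+\infty[$, whose second
coordinate is the distance to $\mathcal C$ (see \cite{Bowd} and
\cite[\S2.2]{PP2}). In particular, a compact component of
$\Ga\bs\Omega\Ga$ has a compact collar.

Let $E$ be a component of $\{\rho>0\}$ in $\Ga\bs\hnc$ whose collar has
finite volume $v$. Let $\widetilde E$ be a component of its preimage in
$\hnc$, and let $\Ga_1$ be the stabiliser of $\widetilde E$. We
identify $E$ with the subset $\Ga_1\bs\widetilde E$ of
$M_1=\Ga_1\bs\hnc$, and we apply Proposition \ref{prop:poincare} to
$\Ga_1$ and $\mathcal C$.

First note that every component of $\{\rho>0\}$ in $M_1$ meets
$\{\rho\geq2\}$ in a set of infinite volume. Indeed, $\Ga$ acts freely
and properly on $\hnc\cup\Omega\Ga$. So the intersection with $\hnc$ of
a small neighbourhood of any point of $\Omega\Ga$ embeds in $M_1$, lies
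in $\{\rho\geq2\}$, and has infinite volume.

Let $f$ be the Lipschitz function on $M_1$ equal to $0$ on
$E\cap\{\rho\geq2\}$, to $2-\rho$ on the collar of $E$, and to $1$
elsewhere. Then $df$ vanishes on $\{\rho<1\}$, and $\|df\|^2=v$. By
Proposition \ref{prop:poincare}, there is a constant $a$ such that
$\|f-a\|^2\leq c\,v$. Since $f$ vanishes on a set of infinite volume,
we have $a=0$. Hence
$$
\Vol\big(M_1-(E\cap\{\rho\geq1\})\big)\leq c\,v\,.
$$
Therefore $E$ is the only component of $\{\rho>0\}$ in $M_1$. As
$\widetilde E$ is $\Ga_1$-invariant, this means that
$\hnc-\mathcal C=\widetilde E$. So $\Omega\Ga$ is connected and
$\Ga_1=\Ga$, and the above inequality gives
$\Vol(\{\rho\leq1\})\leq c\,v$. By Bowditch's criterion (F5) in
\cite{Bowd}, a torsion-free discrete group whose convex core has a
uniform neighbourhood of finite volume is geometrically finite. \cqfd

{\small
\begin{thebibliography}{Wang}

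\bibitem[Bowd]{Bowd} B.~H.~Bowditch, {\it Geometrical finiteness with
variable negative curvature}, Duke Math. J. {\bf 77} (1995) 229--274.

\bibitem[Bowe]{Bowen} L.~Bowen, {\it Free groups in lattices}, Geom.
Topol. {\bf 13} (2009) 3021--3054.

\bibitem[Cor]{Cor} K.~Corlette, {\it Hausdorff dimensions of limit sets
I}, Invent. Math. {\bf 102} (1990) 521--541.

\bibitem[CI]{CI} K.~Corlette and A.~Iozzi, {\it Limit sets of discrete
groups of isometries of exotic hyperbolic spaces}, Trans. Amer. Math.
Soc. {\bf 351} (1999) 1507--1530.

\bibitem[Dem]{Dem} J.-P.~Demailly, {\it Complex analytic and
differential geometry}, online book, 2012.

\bibitem[DL]{DL} S.~Dey and B.~Liu, preprint on complex hyperbolic
Kleinian groups with large critical exponents.

\bibitem[DF]{DF} H.~Donnelly and C.~Fefferman, {\it $L^2$-cohomology
and index theorem for the Bergman metric}, Ann. of Math. {\bf 118}
(1983) 593--618.

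\bibitem[Gro]{Gro} M.~Gromov, {\it K\"ahler hyperbolicity and
$L_2$-Hodge theory}, J. Differential Geom. {\bf 33} (1991) 263--292.

\bibitem[Kap]{Kap} M.~Kapovich, {\it A survey of complex hyperbolic
Kleinian groups}, in ``In the tradition of Thurston II'', Springer,
2022.

\bibitem[MD]{MD} G.~Marinescu and T.-C.~Dinh, {\it On the
compactification of hyperconcave ends and the theorems of Siu-Yau and
Nadel}, Invent. Math. {\bf 164} (2006) 233--248.

\bibitem[NR]{NR} T.~Napier and M.~Ramachandran, {\it The $L^2$
$\overline\partial$-method, weak Lefschetz theorems, and the topology
of K\"ahler manifolds}, J. Amer. Math. Soc. {\bf 11} (1998) 375--396.

\bibitem[PP1]{PP1} J.~Parkkonen and F.~Paulin, {\it Counting and
equidistribution in Heisenberg groups}, arXiv:1402.7225.

\bibitem[PP2]{PP2} J.~Parkkonen and F.~Paulin, {\it Counting common
perpendicular arcs in negative curvature}, arXiv:1305.1332.

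\bibitem[PP3]{PP3} J.~Parkkonen and F.~Paulin, {\it On strictly convex
subsets in negatively curved manifolds}, J. Geom. Anal. {\bf 22} (2012)
621--632.

\bibitem[Wal]{Wal} R.~Walter, {\it Some analytical properties of
geodesically convex sets}, Abh. Math. Sem. Univ. Hamburg {\bf 45}
(1976) 263--282.

\bibitem[Wang]{Wang} X.~Wang, {\it An integral formula in K\"ahler
geometry with applications}, Commun. Contemp. Math. {\bf 19} (2017).

\bibitem[Yue]{Yue} C.~Yue, {\it Webster curvature and Hausdorff
dimension of complex hyperbolic Kleinian groups}, in ``Dynamical
systems'', World Scientific, 1999.

\end{thebibliography}}

\end{document}
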